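# Exponential mixing for the critical and subcritical stochastic quasi-geostrophic equation with highly degenerate noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the dissipative surface quasi-geostrophic equation on $\mathbb T^2$ with additive white-in-time noise, for every $\alpha\in[\frac12,1)$ and every viscosity. Forcing four Fourier modes is shown to suffice for a unique invariant measure and exponential convergence to it. This includes the critical case $\alpha=\frac12$. For $\alpha>\frac12$ the same noise gives the strong Feller property and exponential convergence in total variation. For regular nondegenerate noise, these two stronger properties hold for $\alpha=\frac12$ as well. The main tool is a lower bound of size $N^{-CN}$ for the Malliavin matrix at frequencies up to $N$.

## 1. Introduction

We consider, on $\mathbb T^2=\mathbb R^2/(2\pi\mathbb Z)^2$, the equation
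$$d\theta+\big(\kappa(-\Delta)^\alpha\theta+u\cdot\nabla\theta\big)\,dt=G\,dW,\qquad \theta(0)=x,\tag{1.1}$$
where the scalar $\theta$ has mean zero and
$$u=R^\perp\theta=(-R_2\theta,R_1\theta).\tag{1.2}$$
Here $\kappa>0$, the $R_j$ are the Riesz transforms, and $W$ is a cylindrical Wiener process on a separable Hilbert space $U$. Throughout, $\frac12\le\alpha<1$. The value $\alpha=\frac12$ is called critical and larger values subcritical.

The deterministic equation describes the surface temperature of a rapidly rotating stratified fluid [CMT]. Its global regularity in the critical case was proved in [KNV, CaV]. Further proofs and long-time estimates are in [Ki, CoV, CTV].

The ergodic theory of (1.1) is due to Röckner, Zhu and Zhu [RZZ]. For $\alpha>\frac12$ they prove unique ergodicity with a polynomial rate, provided that all modes up to a threshold depending on $\kappa$ and on the noise strength are forced [RZZ, Theorem 5.13]. For $\alpha>\frac23$ and nondegenerate noise they prove the strong Feller property and an exponential rate [RZZ, Theorems 6.3 and 6.13]. We know of no later improvement of these results.

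For the 2D Navier–Stokes equations, Hairer and Mattingly obtained exponential mixing in a Wasserstein distance with four forced modes [HM06, HM08]. Their method needs moments of the Jacobian, and no such bounds are known for (1.1); see [RZZ, Remark 5.10(iv)]. The fractionally dissipated Euler equation has a similar difficulty and was treated in [CGV], with many forced modes. Recently Liu, Lu and Shi [LLS] gave a general criterion that needs only moments of the logarithm of the amplification. It yields polynomial rates of every order.

*Main results for $\alpha\ge\frac12$.* Suppose that the noise is Gevrey regular in space and acts on a set of modes satisfying the condition of [HM06]. An example, admissible for every $\kappa>0$, is
$$GW=\beta_1\sin\xi_1+\beta_2\cos\xi_1+\beta_3\sin(\xi_1+\xi_2)+\beta_4\cos(\xi_1+\xi_2).$$
We prove that (1.1) is globally well posed in $H^3$ (Proposition 3.2) and has a unique invariant measure $\mu$. Moreover,
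$$\Big|Ef(\theta(t,x))-\int f\,d\mu\Big|\le C(x)\,e^{-ct}\operatorname{Lip}f$$
for every $f$ that is Lipschitz in the $L^2$ norm (Theorem 5.1).

*Additional results in total variation.* For the same noise, $\alpha>\frac12$ and $p>2/(2\alpha-1)$, the semigroup is strong Feller on $L^p$ and
$$\|P_t(x,\cdot)-\mu\|_{\rm var}\le C\big(1+\|x\|_{L^p}^p\big)e^{-ct}$$
(Theorem 6.1). For sufficiently regular nondegenerate noise, the strong Feller property and exponential convergence in total variation hold on $H^3$ for all $\alpha\ge\frac12$.

The proofs rest on a gradient estimate in which the dependence on the frequency $N$ is explicit (Theorem 4.5). We use the approximate integration by parts of [HM06], fed by an observability inequality as in [LXZ]. The Malliavin matrix is usually bounded with a Norris-type lemma [MP, HM11], which loses a power at every bracket. We use instead the anti-concentration inequality of [CW] and a determinant argument familiar from sequential regression [APS]. The resulting cost is $N^{CN}$.

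For $\alpha>\frac12$ the dissipation $e^{-ctN^{2\alpha}}$ beats this cost. An iteration modelled on the Lebeau–Robbiano method [LR, Mi] then gives the strong Feller property. For the link between this property and null controllability see [LX]. For earlier strong Feller results with finitely many unforced modes see [EH].

The case $\alpha=\frac12$ is borderline, for the following reason. Two solutions at distance $e^{-L}$ can be coupled so that $L$ gains $cL/\log L$ per step, so $\log L$ grows like $\sqrt t$. An excursion of $\|\theta\|_{L^\infty}$ to height $M$ has probability $e^{-cM^2}$ and lowers $L$ by at most $e^{CM}$. Undoing the coupling at time $t$ therefore has probability $e^{-ct}$. We make this precise with the weak Harris theorem of [HMS] and a very concave transport cost. A logarithmic cost serves a similar purpose in [LLS].

Three questions are not settled here. We say nothing about $\alpha<\frac12$. We do not know whether total variation convergence holds for $\alpha=\frac12$ with degenerate noise. Finally, we require more spatial regularity of the noise than [RZZ] does. All noises in [RZZ] with finitely many Fourier modes are covered, but the rougher ones are not.

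Section 2 contains the hypotheses and some tools. Section 3 gives the a priori bounds, and Section 4 the gradient estimate. Exponential ergodicity is proved in Section 5 and convergence in total variation in Section 6.

## 2. Notations and preliminaries

Lebesgue measure on $\mathbb T^2$ is normalized to have mass one. Let $H$ be the space of mean-zero $L^2$ functions, with norm $|\cdot|$ and inner product $\langle\cdot,\cdot\rangle$. Let $(e_k)_{k\in\mathbb Z^2\setminus\{0\}}$ be the real orthonormal basis in which $e_k$ and $e_{-k}$ are multiples of the sine and cosine of $k\cdot\xi$. We write $\Pi_N$ for the projection onto $H_N=\operatorname{span}\{e_k:|k|\le N\}$. Set
$$A=\kappa(-\Delta)^\alpha,\qquad B(f,g)=R^\perp f\cdot\nabla g=\operatorname{div}(gR^\perp f),\qquad \tilde B(f,g)=B(f,g)+B(g,f).$$
For a fixed $\gamma\in(0,\frac12]$ put
$$\|f\|_{s,a}^2=\sum_k|k|^{2s}e^{2a|k|^\gamma}|\hat f_k|^2,\qquad \|f\|_s=\|f\|_{s,0}=\|f\|_{H^s}.$$
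The closed ball of radius $R$ in $H^3$ is $\mathfrak B_R$. Lipschitz constants of test functions refer to $|\cdot|$. Constants may depend on $\alpha$, $\kappa$ and $G$.

One of the following two hypotheses is always in force.

**Hypothesis H.1** (degenerate noise). For some $\gamma\in(0,\frac12]$, $G$ is Hilbert–Schmidt from $U$ into $\mathcal Y=\{f:\|f\|_{0,2}<\infty\}$. The range of $G$ contains $e_k$ for all $k$ in a finite set $Z=-Z$ that generates $\mathbb Z^2$ and contains two vectors of different lengths.

**Hypothesis H.2** (nondegenerate noise). $G$ is Hilbert–Schmidt from $U$ into $\mathcal Y=H^5$, and its range contains $H^s$ for some $s$.

The noise of [RZZ, Hypothesis E.3] satisfies H.2 when its exponent exceeds $6-\alpha$.

Write $z=GW$ and $|z|_T=\sup_{t\le T}\|z(t)\|_{\mathcal Y}$. Being a centred Gaussian process, $z$ satisfies $P(|z|_T\le\epsilon)>0$ for all $\epsilon>0$. By Fernique's theorem and scaling, $P(|z|_T>r)\le Ce^{-cr^2/T}$.

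Under H.1, $GG^*$ dominates $b^2$ times the projection onto $\operatorname{span}\{e_k:k\in Z\}$, for some $b>0$. Under H.2 the same holds for every $N$, with $Z=\{0<|k|\le N\}$ and $b=cN^{-s}$. In both cases we may therefore realize $z$ as
$$z=b\sum_{k\in Z}\beta_ke_k+z',\tag{2.1}$$
with standard Brownian motions $\beta_k$ and a $\mathcal Y$-valued Wiener process $z'$, all independent.

We solve (1.1) pathwise. A solution is a function $\theta=v+z\in C_tH^3\cap L^2_tH^{3+\alpha}$ with
$$\partial_tv+Av+B(\theta,v)=-Az-B(\theta,z).\tag{2.2}$$
We denote it by $\theta(t,x)$. Let $J_{s,t}$ be the solution operator of the linearized equation $\partial_t\rho+A\rho+\tilde B(\theta,\rho)=0$.

**Lemma 2.1.** *Let $0\le a\le1$. For $s\in\{0,2,3\}$,*
$$|\langle B(f,g),g\rangle_{s,a}|\le C\|f\|_{3,a}\|g\|_{s,a}\|g\|_{s+1/2,a}.$$
*Moreover, $\|B(g,f)\|_{s,a}\le C\|f\|_{3,a}\|g\|_{s,a}$ for $s\in\{0,2\}$, and $\|B(g,f)\|_{3,a}\le C\|f\|_{4,a}\|g\|_{3,a}$.*

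*Proof.* Let $w(k)=|k|^se^{a|k|^\gamma}$. Since $R^\perp f$ is divergence free, the first expression is at most
$$\sum_{j,l}|w(l+j)-w(l)|\,|l|\,|\hat f_j|\,|\hat g_l|\,w(l+j)|\hat g_{l+j}|.$$
If $|j|\le|l|/2$, then $|w(l+j)-w(l)||l|\le C|j|e^{a|j|^\gamma}|l|^{1/2}w(l)$. Otherwise it is at most $C|j|^s|l|e^{a|j|^\gamma}e^{a|l|^\gamma}$, and $|l|<2|j|$. Now use Young's convolution inequality and $\|\hat f\|_{\ell^1}\le C\|f\|_{3/2}$. The other bounds follow in the same way from the subadditivity of $|k|^\gamma$. ∎

Put $a(t)=t$ under H.1 and $a(t)=0$ under H.2.

**Lemma 2.2.** *For $x\in H^3$ there is a unique solution, which continues as long as $\|\theta\|_3$ stays bounded. Solutions with the same noise satisfy*
$$|\theta(t,x)-\theta(t,y)|\le|x-y|\exp\Big(C\int_0^t\|\theta(s,x)\|_3\,ds\Big).\tag{2.3}$$
*If $R\ge1$, $T\le cR^{-2}$ and $\|x\|_3+|z|_T\le R$, then the following hold on $[0,T]$.*

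1. *$\|v(t)\|_{3,a(t)}^2\le\|x\|_3^2+CR^4t\le2R^2$.*
2. *$J_{s,t}$ is bounded by $C_R$ in the norm $\|\cdot\|_{0,a}$, for $0\le a\le a(s)$.*
3. *$\theta(t)\in H^2$ and $J_{s,t}\in L(H)$ are $C_R$-Lipschitz functions of $(x,z)$ for the norm $\|x\|_2+|z|_T$.*
4. *The derivative of $\theta(T)\in H$ in the direction $(x',\int_0^\cdot g)$, where $x'\in H^3$ and $g\in L^2(0,T;\mathcal Y)$, is $J_{0,T}x'+\int_0^TJ_{s,T}g(s)\,ds$.*

*Proof.* Differentiating the weight $e^{a(t)|k|^\gamma}$ produces a term bounded by $\|v\|_{3,a(t)}\|v\|_{7/2,a(t)}$. So Lemma 2.1 and $\alpha\ge\frac12$ give
$$\frac d{dt}\|v\|_{3,a(t)}^2+\kappa\|v\|^2_{3+\alpha,a(t)}\le C\big(1+\|v\|_{3,a(t)}+|z|_T\big)^4.$$
This proves (1) and, by Galerkin approximation, local existence. Continuity in $H^3$ follows from $\partial_tv\in L^2_tH^{3-\alpha}$. The $L^2$ energy estimate for a difference of solutions is (2.3), which gives uniqueness.

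Lemma 2.1 with $s=0$ gives (2), together with the bound $\int\|\rho\|_{1/2}^2\,dt\le C_R|\rho(s)|^2$. With $s=2$ it gives (3) for $\theta$. Let $\zeta$ be the difference of two solutions. The difference of the two linearized flows solves a linearized equation with source $\tilde B(\zeta,\rho)$, and $\|\tilde B(\zeta,\rho)\|_{-1/2}\le C\|\zeta\|_2\|\rho\|_{1/2}$. This gives (3) for $J_{s,t}$. The remainder in (4) has source $B(\zeta,\zeta)$, whose $L^2$ norm is at most $C\|\zeta\|_2^2$. ∎

**Lemma 2.3.** *Let $\nu$ be a product of $d$ measures, each uniform on $[0,1]$ or standard Gaussian. Let $p$ be a real polynomial of degree at most $m$, and let $p_0$ be one of its coefficients. Then*
$$\nu\big(|p|\ge(Cdm)^{-5m}|p_0|\big)\ge\tfrac34,$$
*with an absolute constant $C$.*

*Proof.* The Carbery–Wright inequality [CW, Theorem 8] states that
$$\nu\big(|p|\le\epsilon\|p\|_{L^2(\nu)}\big)\le Cm\epsilon^{1/m}$$
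for every log-concave probability measure $\nu$. It remains to bound $|p_0|$ by the $L^2(\nu)$ norm.

The one-dimensional $L^2$ Markov inequalities give $\|\partial_iq\|\le Cm^2\|q\|$ in $L^2(\nu)$ whenever $\deg q\le m$. Integrate the identity $q(0)=\sum_\beta(-y)^\beta\partial^\beta q(y)/\beta!$ against $\nu$. It has at most $(d+1)^m$ terms, and $\|y^\beta\|\le2^{|\beta|}\beta!$. Hence $|q(0)|\le(Cdm^2)^m\|q\|$. Taking for $q$ a derivative of $p$, we obtain $|p_0|\le(Cdm)^{4m}\|p\|$. ∎

For a cost $d$, let $W_d(\nu_1,\nu_2)$ be the infimum of $\int d\,d\pi$ over all couplings $\pi$. The next lemma is a form of the weak Harris theorem [HMS, Theorem 4.8]. We recall the argument.

**Lemma 2.4.** *Let $P$ be a Markov kernel on a Polish space, and let $V\ge1$ satisfy $PV\le V/2+K$. Let $d$ be a cost with values in $[0,1]$ that is either continuous or equal to $1_{x\ne y}$. Assume:*

*(a) for some $\vartheta<1$, $W_d(P(x,\cdot),P(y,\cdot))\le\vartheta d(x,y)$ whenever $d(x,y)<1$;*

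*(b) for every $R$ there is $j$ with $\sup_{V(x),V(y)\le R}W_d(P^j(x,\cdot),P^j(y,\cdot))<1$.*

*Then $\tilde d(x,y)=\big(d(x,y)(V(x)+V(y))\big)^{1/2}$ satisfies*
$$W_{\tilde d}(P^j(x,\cdot),P^j(y,\cdot))\le Ce^{-cj}\tilde d(x,y)\qquad\text{for all }j.$$

*Proof.* Optimal couplings for $d$ can be chosen measurably; see [Vi, Corollary 5.22], or use the maximal coupling. Hence (a) also holds for every power of $P$.

Take $j$ as in (b) for $R=16K$, and call the supremum $1-p$. Put $S=V(x)+V(y)$ and $d_\beta=(d(1+\beta S))^{1/2}$. By Cauchy–Schwarz, the laws at time $j$ satisfy $W_{d_\beta}^2\le W_d\cdot(1+\beta S/2+4\beta K)$. The ratio of this bound to $d_\beta(x,y)^2$ is at most

- $\vartheta(1+4\beta K)$ if $d<1$;
- $(1-p)(1+4\beta K)$ if $d=1$ and $S\le16K$;
- $(1+12\beta K)/(1+16\beta K)$ if $d=1$ and $S>16K$.

For small $\beta$ all three numbers are below one. The same computation shows that a single step increases $W_{d_\beta}$ by at most a constant factor. Iteration finishes the proof, since $d_\beta$ and $\tilde d$ are comparable. ∎

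## 3. Global solutions and a priori estimates

We use the representation
$$Af(\xi)=\kappa c_\alpha\,{\rm p.v.}\!\int_{\mathbb R^2}\frac{f(\xi)-f(\xi+\zeta)}{|\zeta|^{2+2\alpha}}\,d\zeta.$$
The periodized kernel is bounded below by a positive constant. Symmetrizing and using that $f$ has mean zero, we get
$$\int|f|^{p-2}f\,Af\ge c_0\|f\|_{L^p}^p,\qquad p\ge2,\tag{3.1}$$
with $c_0>0$ independent of $p$ (compare [CGV]). Then (2.2) gives
$$\frac d{dt}\|v\|_{L^p}\le-c_0\|v\|_{L^p}+C_p\|z\|_{\mathcal Y}\big(1+\|z\|_{\mathcal Y}+\|v\|_{L^p}\big).\tag{3.2}$$

The next lemma combines a time-dependent modulus of continuity [KNV, Ki] with the small-shock argument of [CoV]. It is essential below that the exponent is linear in $M$.

**Lemma 3.1.** *There are $M_0$ and $C'\ge1$ with the following property. Let $M\ge M_0$, and suppose that on $[t_0,t_1]$*
$$\|\theta\|_{L^\infty}\le M,\qquad\|z\|_{\mathcal Y}\le M,\qquad\|u\|_{L^\infty}\le e^M.$$
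*Then $\|\theta(t)\|_3\le e^{C'M}$ for $t\in[t_0+e^{-M},t_1]$.*

*Proof.* We have $\|v\|_{L^\infty}\le C_1M$. Fix $0<\epsilon_1\ll\epsilon\ll1$, independent of $M$. Put
$$r_*=e^{-2M},\qquad\delta=r_*e^{-2C_1M/\epsilon_1},\qquad\omega(t,r)=\epsilon+\epsilon_1\log\Big(1+\frac{r+(r_*+t_0-t)_+}{\delta}\Big).$$

*Step 1.* We claim that $v(t,\xi+h)-v(t,\xi)<\omega(t,|h|)$ for all $t,\xi,h$. This is clear if $t=t_0$, $h=0$ or $|h|\ge r_*$. If the claim fails, equality occurs at a first time $t$, for some $\xi$ and some $h$ with $0<r=|h|<r_*$.

The function $g=v(\cdot+h)-v$ attains its maximum $\omega_0=\omega(t,r)\ge\epsilon$ at $\xi$. At this point
$$\nabla v(\xi+h)=\nabla v(\xi),\qquad|\nabla v(\xi)|\le\epsilon_1/r,\qquad\partial_tg(\xi)\ge-\epsilon_1/r.\tag{3.3}$$
The form of $\omega$ also gives
$$|v(\xi+\zeta)-v(\xi)|\le\omega_0\big(1+\log_+(|\zeta|/r)\big).\tag{3.4}$$
Set
$$D=\int_{|\zeta|<1}\big(\omega_0-g(\xi+\zeta)\big)|\zeta|^{-3}\,d\zeta.$$
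The integrand is nonnegative, so $Ag(\xi)\ge cD$.

Let $\phi$ be a standard mollifier at scale $Kr$. By (3.4),
$$\int\phi(\zeta)g(\xi+\zeta)\,d\zeta=\int\big(\phi(\zeta-h)-\phi(\zeta)\big)\big(v(\xi+\zeta)-v(\xi)\big)\,d\zeta\le\frac{C\log K}K\,\omega_0 .$$
For a large absolute constant $K$ this is at most $\omega_0/2$. Hence $D\ge c\,\omega_0/r$.

Next write $u=\mathcal K*v+u_1$, where $\|\nabla u_1\|_{L^\infty}\le CM$. Here $\mathcal K$ is odd, is supported in the unit disc, and satisfies $|\mathcal K|+|\zeta||\nabla\mathcal K|\le C|\zeta|^{-2}$. To estimate $\mathcal K*g(\xi)$, split $\mathcal K$ with a smooth radial cutoff between $2r$ and $4r$.

In the inner part we may replace $g$ by $g-\omega_0$, which gives the bound $CrD$. In the outer part we move the difference onto the kernel and use (3.4). This gives
$$Cr\int_{|\zeta|>r}\omega_0\big(1+\log(|\zeta|/r)\big)|\zeta|^{-3}\,d\zeta\le C\omega_0\le CrD.$$
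Thus $|u(\xi+h)-u(\xi)|\le Cr(D+M)$.

The right side of (2.2) is bounded pointwise by $CMe^M$. Therefore
$$\partial_tg(\xi)\le-cD+C\epsilon_1(D+M)+CMe^M\le-c'\epsilon/r,$$
because $\epsilon_1$ is small and $1/r>e^{2M}$. This contradicts (3.3) if $\epsilon_1<c'\epsilon$.

*Step 2.* Let $t\ge t_0+r_*$. By Step 1, $v$ differs by at most $2\epsilon$ from its mollification at scale $\delta$. Put $Y=\|v\|_{7/2}$. We apply to this difference the Gagliardo–Nirenberg inequality [BM]
$$\|\nabla^if\|_{L^{7/i}}\le C\|f\|_{L^\infty}^{1-2i/7}\|f\|_{7/2}^{2i/7},\qquad i=1,2,3.$$
It yields
$$\|\nabla^iv\|_{L^{7/i}}\le C\epsilon^{1-2i/7}Y^{2i/7}+CM\delta^{-i}.$$
We now use the Leibniz rule, $\operatorname{div}R^\perp v=0$, Hölder's inequality and the $L^p$ bounds for the Riesz transforms:
$$|\langle B(v,v),v\rangle_3|\le C\sum_{i=1}^3\|\nabla^iv\|_{L^{7/i}}\|\nabla^{4-i}v\|_{L^{7/(4-i)}}\|\nabla^3v\|_{L^{7/3}}\le C\epsilon Y^2+e^{CM}(1+Y)^{12/7}.$$
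By Lemma 2.1, the terms of the $H^3$ energy identity that contain $z$ are at most $CM(M+\|v\|_3)Y$. Also $\|v\|_3\le|v|^{1/7}Y^{6/7}$.

Fix $\epsilon$ with $C\epsilon\le\kappa/4$. Then $y=\|v\|_3^2$ satisfies
$$y'+cM^{-1/3}y^{7/6}\le e^{CM}.$$
Whatever its initial value, $y(t)\le e^{CM}\big(1+(t-t_0-r_*)^{-6}\big)$. ∎

We measure the size of a state by
$$m(x)=\|x\|_{L^\infty}+\log(e+\|x\|_3).$$

**Proposition 3.2.** *There are $T_*\ge2$ and $C_*,M_0,c>0$ such that, for $M\ge\max(M_0,4m(x))$, the event*
$$\sup_{t\le T_*}m(\theta(t,x))\le C_*M,\qquad m(\theta(T_*,x))\le M/16\tag{3.5}$$
*has probability at least $1-e^{-cM^2}$. It contains $\{|z|_{T_*}\le\epsilon(M)\}$ for some $\epsilon(M)>0$ independent of $x$. In particular, solutions are almost surely global and define a Markov semigroup $(P_t)$ on $H^3$.*

*Proof.* Let $\epsilon_0=1/(100(1+C'))$, and choose $T_*\ge2$ with $e^{-c_0(T_*-1)/2}\le2\epsilon_0$. Put $p=M^{3/2}$.

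*Step 1.* Consider the conditions
$$|z|_{T_*}\le\epsilon_0M,\qquad\|\theta(t)\|_{L^p}\le e^{-c_0t/2}\|x\|_{L^\infty}+\epsilon_0M,\tag{3.6}$$
the second one for all $t\le T_*$ at which the solution exists. By (3.2), they hold if $|z|_{T_*}$ is small enough in terms of $M$.

To estimate their probability, apply Itô's formula to $\Psi=(\|\theta\|_{L^p}^p+p^{p/2})^{1/p}$. The transport term vanishes. By (3.1) and the concavity of $s\mapsto s^{1/p}$,
$$d\Psi\le\Psi^{1-p}\big(-c_0\|\theta\|_{L^p}^p+Cp\|\theta\|_{L^p}^{p-2}\big)dt+d\mathsf M\le(-c_0\Psi+C\sqrt p)\,dt+d\mathsf M .$$
Here $\mathsf M$ is a martingale with $d\langle\mathsf M\rangle\le C\,dt$, and $C$ does not depend on $p$. Hence
$$\Psi(t)\le e^{-c_0t}\|x\|_{L^\infty}+C\sqrt p+2\sup_{s\le t}|\mathsf M_s|.$$
Since $\sqrt p=o(M)$, the exponential martingale inequality shows that (3.6) has probability at least $1-e^{-cM^2}$.

*Step 2.* Assume (3.6), and work up to the first time at which $\|\theta\|_3=2e^{C'M}$. Near a maximum point of $|\theta|$ we have $|\theta|\ge\|\theta\|_{L^\infty}-1$ on a disc of radius $ce^{-C'M}$. Therefore
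$$\|\theta(t)\|_{L^\infty}\le1+(Ce^{C'M})^{2/p}\|\theta(t)\|_{L^p}\le\tfrac12e^{-c_0t/2}M+3\epsilon_0M\le M.$$
The standard logarithmic inequality gives
$$\|u\|_{L^\infty}\le C(1+\|\theta\|_{L^\infty})\log(e+\|\theta\|_3)\le CM^2.$$
So Lemma 3.1 yields $\|\theta(t)\|_3\le e^{C'M}$ for $t\ge e^{-M}$. For $t\le e^{-M}$ the same bound follows from Lemma 2.2 with $R=2e^{M/4}$. The stopping time thus exceeds $T_*$, which proves the first part of (3.5).

On $[T_*-1,T_*]$ we have $\|\theta\|_{L^\infty}\le4\epsilon_0M$. Lemma 3.1, applied with $4\epsilon_0M$ in place of $M$, gives $m(\theta(T_*))\le4\epsilon_0(1+C')M+2\le M/16$. ∎

Integrating the tail bound in Proposition 3.2, we find $\eta>0$ and $K$ such that $V=e^{\eta m^2}$ satisfies
$$P_{T_*}(V^2)\le CV^{1/8},\qquad P_{T_*}V\le V/2+K,\qquad\sup_{t\le T_*}P_tV\le Ce^{Cm^2}.\tag{3.7}$$

**Corollary 3.3.** *For every $R$ there is $R_1$ with the following property. For every $r>0$ there are $j\in\mathbb N$ and $\epsilon>0$ such that, on $\{|z|_{jT_*}\le\epsilon\}$,*
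$$m(\theta(jT_*,x))\le R_1\quad\text{and}\quad|\theta(jT_*,x)|\le r\qquad\text{whenever }m(x)\le R.$$

*Proof.* Apply Proposition 3.2 on consecutive intervals with $M=\max(M_0,4R)$. Then use (3.2) with $p=2$. ∎

## 4. A quantitative gradient estimate

### 4.1. The Malliavin matrix of a Galerkin system

In this subsection we assume H.1. The integer $N$ is large in terms of a given $R$, and $n=\lceil N^{4/\gamma}\rceil\ge N^8$.

**Lemma 4.1.** *There is $C_0$ with the following property. If $\psi\in H_n$ and $|\Pi_N\psi|\ge\frac1{20}$, then there are $q\le C_0N$ and $k_0,\dots,k_q\in Z$ such that*
$$Y=\tilde B\big(e_{k_q},\dots\tilde B(e_{k_2},\tilde B(e_{k_1},e_{k_0}))\dots\big)$$
*satisfies $|\langle\psi,Y\rangle|\ge e^{-CN}$. All intermediate terms belong to $H_n$.*

*Proof.* For $E_k=e^{ik\cdot\xi}$ we have
$$\tilde B(E_j,E_l)=\pm(j^\perp\cdot l)\big(|j|^{-1}-|l|^{-1}\big)E_{j+l}.$$
Call a step $l\to l+j$ with $j\in Z$ admissible if this coefficient is nonzero. Its modulus is then at least a constant $c>0$ depending on $Z$.

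Admissibility means that $j$ and $l$ are not parallel and have different lengths, exactly as for the Navier–Stokes equations. By [HM06, Section 4], the assumptions on $Z$ imply that every $l\ne0$ is reached from $Z$ by admissible steps.

We check that $C|l|$ steps suffice. Fix nonparallel $j_1,j_2\in Z$ and write $l=a_1j_1+a_2j_2$. Suppose that $|l|$ is large and, by symmetry, that $a_1\ge|a_2|$. If $a_2\ne0$, one admissible step leads from $l-j_1$ to $l$. If $a_2=0$, the steps $j_1,j_1,-j_2$ lead from $l-2j_1+j_2$ to $l$. In both cases the starting point has a value of $|a_1|+|a_2|$ smaller by one, so the bound follows by induction.

Now choose $|l|\le N$ with $|\langle\psi,E_l\rangle|\ge c/N$, and take such a chain to $l$. Expanding each $E_j$, $j\in Z$, in $e_j$ and $e_{-j}$ gives at most $2^{q+1}$ terms. One of them has the required size. ∎

Put $F(X)=-AX-\Pi_nB(X,X)$, and consider on $H_n$ the equation
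$$dX=F(X)\,dt+\Pi_n\,dz.\tag{4.1}$$
By (2.1), we may write $\Pi_nz=G_n\beta$ with a Brownian motion $\beta$ of dimension $d\le Cn^2$. Here $\|G_n\|\le C$, and the column of $G_n$ with index $k\in Z$ is $be_k$.

Every Fourier coefficient of $gR^\perp f$ is at most $|f||g|$. Hence
$$|\Pi_nB(f,g)|\le Cn^2|f||g|,\qquad f,g\in H.\tag{4.2}$$
In particular, $|F|+\|DF\|\le C_Rn^2$ on the complex ball of radius $R+2$. Let $K(t)$ be the inverse of the Jacobian of (4.1), and set
$$\mathcal O_t(\psi)=\sum_{k\in Z}\int_0^t\langle\psi,K(s)e_k\rangle^2\,ds.$$

**Lemma 4.2.** *There are $C_1$ and $\tau=\tau(N)\in[N^{-C_1},n^{-6}]$ such that*
$$P\big(\mathcal O_\tau(\psi)\ge N^{-C_1N}\big)\ge\tfrac13$$
*for all deterministic $X(0),\psi\in H_n$ with $|X(0)|\le R+1$, $|\psi|\le2$ and $|\Pi_N\psi|\ge\frac1{20}$.*

*Proof.* Take $k_0,\dots,k_q$ and $Y$ from Lemma 4.1, and put $q_*=\lceil C_0N\rceil$.

*Step 1. A holomorphic function.* Fix continuous paths $\mathsf b_1,\dots,\mathsf b_{2q_*}:[0,1]\to\mathbb R^d$ that vanish at both endpoints and have coordinates bounded by $N$. For $\sigma_i\in\mathbb C$ and $w_i\in\mathbb C^d$, let $\Phi_i$ be the time-one map of
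$$X(r)=X(0)+\sigma_i^2\int_0^rF(X)\,dr'+G_n\big(rw_i+\sigma_i\mathsf b_i(r)\big).$$
With $\Phi=\Phi_{2q_*}\circ\dots\circ\Phi_1$, define
$$g\big((\sigma_i,w_i)_i\big)=\big\langle\psi,D\Phi(X(0))^{-1}e_{k_0}\big\rangle.$$
Suppose that all scalar variables have modulus at most $n^{-2}$. The total displacement is then at most $C_RN^2/n<1$, and $\|D\Phi^{-1}\|\le2$. So $g$ is holomorphic and bounded by $4$ on this polydisc.

*Step 2. One Taylor coefficient.* For a vector field $\mathsf V$ write $\Phi^*\mathsf V=D\Phi^{-1}(\mathsf V\circ\Phi)$. Then
$$g=\big\langle\psi,(\Phi_1^*\cdots\Phi_{2q_*}^*e_{k_0})(X(0))\big\rangle.$$
If $\sigma_i=0$, then $\Phi_i$ is the translation by $G_nw_i$. If $w_i=0$, then $\Phi_i=\mathrm{Id}+\sigma_i^2F+O(\sigma_i^3)$, because $\mathsf b_i(1)=0$.

Let $e$ be a constant vector field. The coefficient of $\sigma_{2i}^2$ in $\Phi_{2i}^*e$ is $Ae+\Pi_n\tilde B(X,e)$. Apply $\Phi_{2i-1}^*$ to this field and take the coefficient of $w_{2i-1,k}$. The result is the constant field $b\,\Pi_n\tilde B(e_k,e)$. Consequently the monomial
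$$\prod_{i=1}^qw_{2i-1,k_{q+1-i}}\,\sigma_{2i}^2,$$
which has degree $3q$, has coefficient $b^q\langle\psi,Y\rangle$ in $g$. This coefficient has modulus at least $e^{-CN}$. It depends neither on $X(0)$ nor on the paths $\mathsf b_i$.

*Step 3. Anti-concentration.* Let $\sigma=N^{-C_2}$, with $C_2$ to be chosen. Substitute $\sigma_i=\sigma s_i$ and $w_i=\sigma s_ia_i$. The $s_i$ are uniform on $[0,1]$ and the $a_i$ are standard Gaussian vectors, all independent.

This substitution sends distinct monomials to distinct monomials. The Taylor polynomial of $g$ of degree $6q_*$ therefore becomes a real polynomial $p(s,a)$ with a coefficient of modulus at least $e^{-CN}\sigma^{3q_*}$. It has degree at most $12q_*$ and at most $n^3$ variables. By Lemma 2.3,
$$|p|\ge N^{-C_3q_*}\sigma^{3q_*}$$
with probability at least $\frac34$, where $C_3$ does not depend on $C_2$.

With probability $1-o(1)$, all coordinates of the $a_i$ are bounded by $N$. Cauchy's estimate along rays then gives $|g-p|\le C(Nn^2\sigma)^{6q_*}$. Fix $C_2$ so large that this is at most
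$$\delta_0:=\tfrac12N^{-C_3q_*}\sigma^{3q_*},$$
and that $\tau:=2q_*\sigma^2\le n^{-6}$.

Now let the $\mathsf b_i$ be independent standard Brownian bridges. They satisfy the bound of Step 1 with probability $1-o(1)$. Altogether, $|g|\ge\delta_0$ with probability at least $\frac12$.

*Step 4. Conclusion.* For fixed $s$, the paths $\sigma_i(ra_i+\mathsf b_i(r))$ are time-rescaled Brownian increments over consecutive intervals of lengths $\sigma_i^2$. So $g$ has the law of $\langle\psi,K(t(s))e_{k_0}\rangle$, where $t(s)=\sigma^2\sum_is_i^2\le\tau$.

By Fubini's theorem, with probability at least $\frac13$ the set of $s$ for which $|\langle\psi,K(t(s))e_{k_0}\rangle|\ge\delta_0$ has measure at least $\frac14$. The density of $s_1^2+s_2^2$ is bounded by one, so that of $t(s)$ is bounded by $\sigma^{-2}$. On this event, therefore, $\mathcal O_\tau(\psi)\ge\delta_0^2\sigma^2/4\ge N^{-C_1N}$. ∎

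We now pass from one direction to all directions at once. Put $\tau_*=n^3\tau\le n^{-3}$.

**Proposition 4.3.** *If $|X(0)|\le R$, then with probability at least $1-e^{-n^2}$ both of the following hold:*
$$|X(t)|\le R+1,\qquad\|K(t)^{\pm1}-I\|\le\tfrac1{100}\qquad(t\le2\tau_*),\tag{4.3}$$
$$|\Pi_N\psi|^2\le N^{C_1N}\mathcal O_{\tau_*}(\psi)+\tfrac1{100}|\psi|^2\qquad\text{for all }\psi\in H_n.\tag{4.4}$$

*Proof.* Since $n^2\tau_*\to0$, (4.3) holds as soon as $|\Pi_nz|\le\frac12$ on $[0,2\tau_*]$. This fails with probability at most $Ce^{-cn^3}$.

Let $\delta=N^{-C_1N}$, and define an increasing sequence of positive matrices by
$$\langle\mathcal C_i\psi,\psi\rangle=\tfrac\delta{100}|\psi|^2+\mathcal O_{i\tau}(\psi),\qquad0\le i\le n^3.$$
Call the index $i<n^3$ *active* if (4.3) holds up to time $i\tau$ and some unit vector $\psi$ satisfies $\langle\mathcal C_i\psi,\psi\rangle<\delta|\Pi_N\psi|^2$.

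For an active index, take the first such $\psi$ from a fixed countable dense subset of the sphere. This choice is measurable at time $i\tau$. We have $\langle\mathcal C_i\psi,\psi\rangle<\delta$ and $|\Pi_N\psi|>\frac1{10}$.

By the Markov property, Lemma 4.2 applies on $[i\tau,(i+1)\tau]$ to the vector $K(i\tau)^*\psi$. With conditional probability at least $\frac13$ we get
$$\langle\mathcal C_{i+1}\psi,\psi\rangle\ge2\langle\mathcal C_i\psi,\psi\rangle.$$
In that case $\mathcal C_i^{-1/2}\mathcal C_{i+1}\mathcal C_i^{-1/2}\ge I$ has an eigenvalue at least $2$, so $\det\mathcal C_{i+1}\ge2\det\mathcal C_i$.

Call $i$ a *success* if it is inactive or if the determinant doubles. The number of successes dominates a binomial variable with parameters $n^3$ and $\frac13$.

Suppose that (4.3) holds and (4.4) fails. Then every index is active. Moreover, $\mathcal C_0=\frac\delta{100}I$ and $\mathcal C_{n^3}\le I$, so the determinant doubles at most $Cn^2N\log N\le n^3/10$ times. This has probability at most $e^{-cn^3}$. ∎

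### 4.2. An observability inequality

We return to (1.1), under either hypothesis. Given $R$, choose $T_R\le1$ so that Lemma 2.2 applies when $x\in\mathfrak B_R$, $T\le T_R$ and $|z|_T\le2$. Define
$$J=J_{0,T},\qquad\mathcal Ah=b\sum_{k\in Z}\int_0^TJ_{s,T}e_k\,h_k(s)\,ds,\qquad\mathcal M=\mathcal A\mathcal A^*,$$
and
$$\varepsilon=e^{-\kappa TN^{2\alpha}/8},\qquad\Gamma_N=\begin{cases}N^{C_RN}&\text{under H.1},\\ N^{C_R}&\text{under H.2}.\end{cases}$$
The constant $C_R$ may grow from line to line. It never depends on $T$ or $N$.

**Proposition 4.4.** *There is $N_R$ with the following property. Let $x\in\mathfrak B_R$, $T\le T_R$ and $N\ge\max(N_R,1/T)$. On $\{|z|_T\le1\}$, apart from an event of probability at most $e^{-N^3}$,*
$$|J^*\varphi|^2\le C_R\big(\varepsilon^2|\varphi|^2+\Gamma_N\langle\mathcal M\varphi,\varphi\rangle\big)\qquad\text{for all }\varphi\in H.\tag{4.5}$$

*Proof.* Put $\varphi(t)=J_{t,T}^*\varphi$, so that
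$$\langle\mathcal M\varphi,\varphi\rangle=b^2\sum_{k\in Z}\int_0^T\langle\varphi(r),e_k\rangle^2\,dr.$$
The energy estimate for the adjoint equation gives
$$\frac d{dt}|\varphi(t)|^2\ge2\kappa N^{2\alpha}\big(|\varphi(t)|^2-|\Pi_N\varphi(t)|^2\big)-C_R|\varphi(t)|^2.\tag{4.6}$$
Under H.2 we have $\int_0^T|\Pi_N\varphi(t)|^2dt=b^{-2}\langle\mathcal M\varphi,\varphi\rangle$, and (4.5) follows by Gronwall's lemma.

Under H.1 it suffices to show that
$$|\Pi_N\varphi(t)|^2\le\Gamma_N\langle\mathcal M\varphi,\varphi\rangle+\tfrac14|\varphi(t)|^2,\qquad\tfrac34T\le t\le T.\tag{4.7}$$
Indeed, (4.6) and (4.7) give $|\varphi(\frac34T)|^2\le\varepsilon^2|\varphi|^2+2\Gamma_N\langle\mathcal M\varphi,\varphi\rangle$, and $|\varphi(0)|\le C_R|\varphi(\frac34T)|$.

At each time $s=T/2+i\tau_*\le T$, start (4.1) from $\Pi_n\theta(s)$, with the same noise as $\theta$. On $\{|z|_T\le1\}$ these starting points are bounded by $C_R$. There are at most $N^{C_1}$ of them. By the Markov property, the conclusions of Proposition 4.3 hold for all of them, apart from an event of probability at most $e^{-N^3}$.

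Given $t\in[\frac34T,T]$, choose such an $s$ with $s+\tau_*\le t\le s+2\tau_*$. Let $J^n$ be the Jacobian of the corresponding Galerkin solution $X$.

For $s\le r\le r'\le t$ and $k\in Z$, Lemma 2.2 bounds $\theta(r')$ and $J_{r,r'}e_k$ in $\|\cdot\|_{0,T/2}$. Their parts outside $H_n$ are therefore at most
$$C_Re^{-Tn^\gamma/2}\le C_Re^{-N^3/2}.$$
By (4.2), their projections onto $H_n$ solve (4.1) and its linearization about $\Pi_n\theta$, up to sources of size $C_Rn^2e^{-N^3/2}$. Since $n^2\tau_*\le1$, Gronwall's lemma gives first $|\theta-X|\le C_Re^{-N^3/2}$, and then
$$|J_{r,t}e_k-J^n_{r,t}e_k|\le C_Re^{-N^3/2}.$$

Apply (4.4) to $\psi=(J^n_{s,t})^*\Pi_n\varphi(t)$. By (4.3), $|\psi-\Pi_n\varphi(t)|\le|\varphi(t)|/100$. Moreover,
$$\langle\psi,(J^n_{s,r})^{-1}e_k\rangle=\langle\varphi(t),J^n_{r,t}e_k\rangle=\langle\varphi(r),e_k\rangle+O\big(e^{-N^3/2}|\varphi(t)|\big).$$
Since $N^{C_1N}e^{-N^3}\to0$, we obtain (4.7). ∎

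### 4.3. Integration by parts

Fix a Lipschitz function $\chi_0:[0,\infty)\to[0,1]$ that equals one on $[0,\frac12]$ and zero on $[1,\infty)$. Set
$$\chi=\chi_0\big(T^{-1/3}|z|_T\big),\qquad Q_Tf(x)=E\big[\chi f(\theta(T,x))\big].$$
The mass $q_T=E\chi$ does not depend on $x$, and $1-q_T\le CT^{1/3}$. We decrease $T_R$ so that $q_T\ge\frac12$ for $T\le T_R$.

**Theorem 4.5.** *Let $T\le T_R$ and $N\ge\max(N_R,1/T)$. For all $x,y\in\mathfrak B_R$ and all bounded Lipschitz $f:H\to\mathbb R$,*
$$|Q_Tf(x)-Q_Tf(y)|\le|x-y|\Big(\Gamma_N\varepsilon^{-4}\|f\|_\infty+C_R\,\varepsilon\operatorname{Lip}f\Big).\tag{4.8}$$

*Proof.* By approximation we may take $f$ smooth and cylindrical. Since $\mathfrak B_R$ is convex, it suffices to bound the derivative of $Q_Tf$ in a direction $x'\in H^3$ with $|x'|=1$. Following [HM06], put
$$\lambda=\varepsilon^2/\Gamma_N,\qquad h=\mathcal A^*(\mathcal M+\lambda)^{-1}Jx'.$$
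Then $Jx'=\mathcal Ah+\lambda(\mathcal M+\lambda)^{-1}Jx'$, and the derivative equals
$$E\big[\chi\,Df(\theta(T))\mathcal Ah\big]+E\big[\chi\,Df(\theta(T))\lambda(\mathcal M+\lambda)^{-1}Jx'\big].\tag{4.9}$$

Inequality (4.5) says that $JJ^*\le C_R\Gamma_N(\mathcal M+\lambda)$. Where it holds,
$$\|\lambda(\mathcal M+\lambda)^{-1}J\|\le\lambda^{1/2}\|(\mathcal M+\lambda)^{-1/2}J\|\le C_R\varepsilon.$$
On the rest of $\{\chi>0\}$ this norm is at most $C_R$, and that event has probability at most $e^{-N^3}\le\varepsilon$. So the second term in (4.9) is at most $C_R\varepsilon\operatorname{Lip}f$.

For the first term, condition on $z'$ in (2.1) and use Malliavin calculus with respect to $(\beta_k)_{k\in Z}$. Each component
$$\chi h_k(t)=\chi\,b\,\big\langle J_{t,T}e_k,(\mathcal M+\lambda)^{-1}Jx'\big\rangle$$
is bounded by $N^{C_R}\lambda^{-1}$. By Lemma 2.2(3) and $T^{-1}\le N$, it is Lipschitz in the supremum norm of $\beta$, with constant $N^{C_R}\lambda^{-2}$. It therefore belongs to $\mathbb D^{1,2}$, and its Malliavin derivative $\mathcal D$ obeys the same bound. The Skorokhod integral $\boldsymbol\delta$ then satisfies [Nu, Section 1.3]
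$$E\,\boldsymbol\delta(\chi h)^2\le E\|\chi h\|^2+E\|\mathcal D(\chi h)\|^2\le N^{C_R}\lambda^{-4}.$$

Let $\tilde\chi$ be a Lipschitz cutoff of $|z|_T$ that equals one on $[0,\frac32]$ and zero on $[2,\infty)$. By Lemma 2.2(4) and duality, the first term in (4.9) equals $E[\tilde\chi f(\theta(T))\boldsymbol\delta(\chi h)]$. This is at most $N^{C_R}\Gamma_N^2\varepsilon^{-4}\|f\|_\infty$. Enlarging $C_R$ gives (4.8). ∎

## 5. Exponential ergodicity for $\alpha\ge\frac12$

**Theorem 5.1.** *Let $\alpha\in[\frac12,1)$ and $\kappa>0$, and assume H.1 or H.2. Then $(P_t)$ has exactly one invariant probability measure $\mu$ on $H^3$, and $\int V\,d\mu<\infty$. There are $C,c>0$ such that*
$$\Big|P_tf(x)-\int f\,d\mu\Big|\le Ce^{Cm(x)^2}e^{-ct}\operatorname{Lip}f$$
*for all $x\in H^3$, all $t\ge0$ and all Lipschitz $f:H\to\mathbb R$.*

*Proof.* Write $P=P_{T_*}$. With small constants $\beta_0,\beta\in(0,1)$ to be chosen, define
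$$\varpi(r)=\exp\big(-\beta_0(\log\log(1/r))^2\big)\qquad(0<r<1/e),$$
and put $\varpi(0)=0$ and $\varpi(r)=1$ for $r\ge1/e$. Set
$$S(x,y)=V(x)+V(y),\qquad\Phi=1+\beta S,\qquad d_0(x,y)=\varpi(|x-y|)\,\Phi(x,y).$$
Steps 1–3 prove that there are $r_0>0$ and $\vartheta<1$ with
$$W_{d_0}(P(x,\cdot),P(y,\cdot))\le\vartheta\,d_0(x,y)\qquad\text{if }|x-y|<r_0.\tag{5.1}$$

Write $r=|x-y|=e^{-L}$ and $\ell=\log L$. The symbol $o(1)$ refers to $L\to\infty$, uniformly in $x$ and $y$. By (3.7), every coupling $(X,Y)$ of $P(x,\cdot)$ and $P(y,\cdot)$ satisfies
$$E\Phi(X,Y)^2\le C\Phi(x,y),\qquad E\Phi(X,Y)\le1+\beta\big(S(x,y)/2+2K\big).\tag{5.2}$$

*Step 1. Very large states and negligible events.* Suppose that $m(x)>\ell/(8C_*)$. Then $\Phi(x,y)\ge\beta e^{2c_1\ell^2}$ for some $c_1>0$. For any coupling,
$$Ed_0(X,Y)\le C\Phi(x,y)^{1/2}\le C\beta^{-1/2}e^{-c_1\ell^2}\Phi(x,y).$$
This is $o(1)d_0(x,y)$ if $\beta_0<c_1$.

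From now on let $m(x)\le\ell/(8C_*)$. Proposition 3.2 with $M=\ell/(2C_*)$ gives
$$P\Big(\sup_{t\le T_*}\|\theta(t,x)\|_3>\sqrt L\Big)\le e^{-c_2\ell^2}.\tag{5.3}$$
Fix $\beta_0<\min(c_1,c_2/2)$. By (5.2) and Cauchy–Schwarz, an event of probability at most $3e^{-c_2\ell^2}$ contributes $o(1)d_0(x,y)$ to $Ed_0(X,Y)$. We call such an event negligible.

Outside the event in (5.3), a common noise increases distances by a factor of at most $e^{C\sqrt L}$, by (2.3). Note that
$$\varpi\big(re^{C\sqrt L}\big)=(1+o(1))\varpi(r).$$

*Step 2. The case $S(x,y)\ge8K$.* Use the same noise for both solutions. By Step 1 and (5.2),
$$Ed_0(X,Y)\le\Big(\frac{1+6\beta K}{1+8\beta K}+o(1)\Big)d_0(x,y).$$

*Step 3. The case $S(x,y)<8K$.* Now $x,y\in\mathfrak B_R$, with $R$ independent of $\beta$. Fix $T=T_R$. Let $N$ be the largest integer with $N^{C_RN}\varepsilon^{-4}\le e^{L/2}$. Since $2\alpha\ge1$, this choice gives
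$$\log(1/\varepsilon)\ge cL/\ell.$$
Put $\delta=r\varepsilon^{1/2}$. The measures $Q_T(x,\cdot)$ and $Q_T(y,\cdot)$ have the same mass $q_T\ge\frac12$. Apply (4.8) and Kantorovich duality for the metric $1\wedge(|x'-y'|/\delta)$. We obtain a measure $\pi$ with these marginals such that
$$\pi\big(|x'-y'|\ge\delta\big)\le e^{-L/2}+C_R\varepsilon^{1/2}\le e^{-c_2\ell^2}.$$

Couple the solutions at time $T$ as follows. With probability $q_T$, sample the pair from $\pi/q_T$. With the remaining probability, drive both solutions by one noise path, sampled with density $(1-\chi)/(1-q_T)$. The marginals are $P_T(x,\cdot)$ and $P_T(y,\cdot)$. On $[T,T_*]$ use a common fresh noise.

Outside a negligible event, we have $|X-Y|\le re^{C\sqrt L}$ in the second branch. In the first branch,
$$|X-Y|\le\delta e^{C\sqrt L}\le\exp\big(-L(1+c/\ell)\big).$$
Since $(\ell+\log(1+c/\ell))^2\ge\ell^2+c$ for large $\ell$, the first branch has $\varpi(|X-Y|)\le e^{-c\beta_0}\varpi(r)$. Together with (5.2), this yields
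$$Ed_0(X,Y)\le\Big(1-\tfrac12(1-e^{-c\beta_0})+6\beta K+o(1)\Big)d_0(x,y).$$
The constant $c$ does not depend on $\beta$. Choosing first $\beta$ and then $r_0$ small proves (5.1).

*Step 4. Conclusion.* Apply Lemma 2.4 on $H^3$ with $d=1\wedge(d_0/\varpi(r_0))$. If $d(x,y)<1$, then $|x-y|<r_0$, so (a) follows from (5.1). Corollary 3.3 brings any two points of a sublevel set of $V$ to $d\le\frac12$, with probability bounded below. This is (b).

We also have $|x-y|\le C\tilde d(x,y)$. If $d<1$, this holds because $\varpi(r)\ge r^2$ for $r<r_0$. If $d=1$, it holds because $|x|\le m(x)$. Hence
$$|P^jf(x)-P^jf(y)|\le Ce^{-cj}\big(V(x)+V(y)\big)\operatorname{Lip}f.\tag{5.4}$$

By (3.7), $\sup_tP_tV(x)<\infty$. The sublevel sets of $V$ are compact in $H$. By (2.3), $P_t$ is Feller on $H^3$ for the topology of $H$. The Krylov–Bogoliubov argument therefore gives an invariant measure $\mu$ with $\int V\,d\mu<\infty$.

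Integrate (5.4) against $P_s(x,\cdot)\otimes\mu$ for $0\le s\le T_*$, and use (3.7). This gives the stated estimate. Since the estimate holds for every $x\in H^3$, there is no other invariant measure. ∎

## 6. Exponential convergence in total variation

We use the convention $\|\nu_1-\nu_2\|_{\rm var}=\sup_E|\nu_1(E)-\nu_2(E)|$. For $\alpha>\frac12$ and $p>2/(2\alpha-1)$, the semigroup extends to mean-zero data in $L^p$ by [RZZ, Theorems 4.3 and 4.4].

**Theorem 6.1.** *Let $\kappa>0$. Assume either H.1 and $\alpha\in(\frac12,1)$, or H.2 and $\alpha\in[\frac12,1)$.*

*(i) For $t>0$, the map $x\mapsto P_t(x,\cdot)$ is continuous from $H^3$ to the total variation norm. In particular, $P_t$ is strong Feller. Moreover,*
$$\|P_t(x,\cdot)-\mu\|_{\rm var}\le CV(x)e^{-ct}.$$

*(ii) If $\alpha>\frac12$ and $2/(2\alpha-1)<p<\infty$, the same continuity holds on $L^p$. The measure $\mu$ is the only invariant measure on $L^p$, and*
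$$\|P_t(x,\cdot)-\mu\|_{\rm var}\le C\big(1+\|x\|_{L^p}^p\big)e^{-ct}.$$

### 6.1. The strong Feller property

**Proposition 6.2.** *Under the assumptions of Theorem 6.1, for all $R,t,\epsilon>0$ there is $C$ such that*
$$\|P_t(x,\cdot)-P_t(y,\cdot)\|_{\rm var}\le\epsilon+C|x-y|,\qquad x,y\in\mathfrak B_R.$$

*Proof.* Let $\delta=\alpha-\frac12$ under H.1 and $\delta=\frac12$ under H.2. For large $L_0$, set
$$L_j=\big(\tfrac{13}{12}\big)^jL_0,\qquad T_j=L_j^{-\delta},\qquad N_j=\Big\lceil\big(8L_j/(\kappa T_j)\big)^{1/(2\alpha)}\Big\rceil.$$
Then $N_j\ge1/T_j$, and the corresponding $\varepsilon$ lies between $e^{-1.1L_j}$ and $e^{-L_j}$.

We also have $\log\Gamma_{N_j}=o(L_j)$. Under H.2 this is clear. Under H.1 it follows from $(1+\delta)/(2\alpha)<1$, and this is where $\alpha>\frac12$ is needed. So on $\mathfrak B_{R+1}$, (4.8) becomes
$$\operatorname{Lip}(Q_{T_j}f)\le e^{5L_j}\|f\|_\infty+e^{-L_j/2}\operatorname{Lip}f.\tag{6.1}$$

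Let $R_j=R+C_R\sum_{i<j}T_i^{1/3}$, which is at most $R+1$ for large $L_0$. By Lemma 2.2(1), the measure $Q_{T_j}(x,\cdot)$ is carried by $\mathfrak B_{R_{j+1}}$ when $x\in\mathfrak B_{R_j}$. A bounded Lipschitz function on such a ball extends to $H$ with the same supremum and Lipschitz constant. We may therefore iterate (6.1).

Let $f$ be Lipschitz with $\|f\|_\infty\le1$. Since $\frac12\sum_{i<j}L_i=6(L_j-L_0)$, we obtain on $\mathfrak B_R$
$$\operatorname{Lip}\big(Q_{T_0}\cdots Q_{T_{j-1}}f\big)\le\sum_{i\ge0}e^{6L_0-L_i}+e^{-6(L_j-L_0)}\operatorname{Lip}f.$$
The function on the left differs from $P_{T_0+\dots+T_{j-1}}f$ by at most $\sum_i(1-q_{T_i})\le C\sum_iT_i^{1/3}$.

Let $j\to\infty$ and put $t_\infty=\sum_iT_i$. By continuity of the paths,
$$|P_{t_\infty}f(x)-P_{t_\infty}f(y)|\le C(L_0)|x-y|+C\sum_iT_i^{1/3}.$$
The right side no longer involves $\operatorname{Lip}f$, so it bounds the total variation distance. For large $L_0$ we have $t_\infty\le t$, and the last term is at most $\epsilon$. The total variation distance does not increase with time, which completes the proof. ∎

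### 6.2. Proof of Theorem 6.1

(i) Continuity follows from Proposition 6.2. For the rate, apply Lemma 2.4 to $P_{T_*}$ and $V$ with $d=1_{x\ne y}$. Condition (a) is trivial.

To check (b), take $R_1$ from Corollary 3.3. By Proposition 6.2 there is $r>0$ such that
$$\|P_{T_*}(x',\cdot)-P_{T_*}(y',\cdot)\|_{\rm var}\le\tfrac12$$
whenever $m(x'),m(y')\le R_1$ and $|x'|,|y'|\le r$. Corollary 3.3 brings both solutions into this set at some time $jT_*$, with probability bounded below. So (b) holds for $j+1$ steps. Integrating the conclusion of Lemma 2.4 against $\mu(dy)$ gives the estimate at multiples of $T_*$. It extends to all $t$ by monotonicity.

(ii) We first show that, for $0<t\le1$,
$$\|\theta(t,x)\|_3\le C\big(t,\|x\|_{L^p},|z|_1\big),\tag{6.2}$$
with a bound that is increasing in the last two arguments.

Let $x\in H^3$. By (3.2), $\|\theta\|_{L^p}$ is bounded on $[0,1]$ in terms of $\|x\|_{L^p}$ and $|z|_1$. The product and Sobolev inequalities [RZZ, Lemmas 2.1 and 2.2] give
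$$|\langle B(\theta,\theta),v\rangle_3|\le C\|\theta\|_{L^p}\|\theta\|_{4-\alpha+2/p}\|v\|_{3+\alpha}.$$
Here $4-\alpha+2/p<3+\alpha$. Interpolating with $|v|$, we find that $y=\|v\|_3^2$ satisfies $y'+cy^{1+\alpha/3}\le C$, with constants depending on $\|x\|_{L^p}$ and $|z|_1$. This proves (6.2) for $x\in H^3$.

For additive noise, the estimate in the proof of [RZZ, Theorem 4.2] is pathwise. It shows that $x_i\to x$ in $L^p$ implies $\theta(t,x_i)\to\theta(t,x)$ in $H^{-1/2}$. So (6.2) and the integrated form of (3.2) extend to $x\in L^p$, and the convergence holds in $H$ for $t>0$. Proposition 6.2 and dominated convergence now give continuity of $P_t(x,\cdot)$ on $L^p$.

By [RZZ, Proposition 5.6],
$$E\|\theta(t,x)\|_{L^p}^p\le e^{-\kappa t}\|x\|_{L^p}^p+C.$$
Hence $1+\|x\|_{L^p}^p$ is a Lyapunov function for $P_{t_1}$ when $t_1$ is large, and it is $\mu$-integrable.

It remains to check (b) of Lemma 2.4 for $d=1_{x\ne y}$. Fix a bounded set of initial data in $L^p$ and a number $r\in(0,1)$. Choose a large multiple $t$ of $t_1$ and a small $\epsilon$. On $\{|z|_{t-1}\le\epsilon\}$, (3.2) gives $\|\theta\|_{L^p}\le r$ on $[t-2,t-1]$. By (6.2), $\theta(t-1)$ then lies in a ball $\mathfrak B_{R_1}$ that does not depend on $r$.

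For small $r$, Proposition 6.2 applied on $[t-1,t]$ yields (b). Lemma 2.4 gives the estimate in (ii), and the estimate implies uniqueness on $L^p$. ∎
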